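\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts, amsmath, amssymb, amsthm}
\usepackage{fullpage}

\DeclareMathOperator{\ld}{ld}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}

\title{An almost linear exponent for $k$-distance sets in Minkowski spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a $k$-distance set ($k>1$) in a $d$-dimensional Minkowski space has at most $k^{d(\log d)^{O(1)}}$ points. The exponent is optimal up to the polylogarithmic factor. We also prove the bound $(k+1)^{(1+\varepsilon)d}\exp(d^{1+\varepsilon})$ for every $\varepsilon>0$ and all large $d$, an approximate form of Swanepoel's conjecture. Both bounds remain valid if distances are counted from each point separately.
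\end{abstract}
\maketitle

\section{Introduction}

A \emph{Minkowski space} is $\R^d$ equipped with a norm $\|\cdot\|$. A subset $X$ of it is a \emph{$k$-distance set} if its points determine at most $k$ non-zero distances. More generally, $X$ is a \emph{locally $k$-distance set} if for every $y\in X$ the numbers $\|x-y\|$, $x\in X$, take at most $k$ non-zero values. We use $|v|$ for the Euclidean length, $\Id$ for the identity matrix and $\preceq$ for the positive semidefinite order on symmetric $d\times d$ matrices. We put $|v|_M=\langle Mv,v\rangle^{1/2}$ and $\ld M=\log\det M$. Logarithms are natural, and throughout the paper
\[
L:=\log d,\qquad T:=L^{19}.
\]

The grid $\{0,1,\dots,k\}^d$ is a $k$-distance set for the maximum norm. K.~Swanepoel~\cite{S99} conjectured that in no $d$-dimensional Minkowski space does a $k$-distance set have more than $(k+1)^d$ points. The case $k=1$ is a theorem of C.\,M.~Petty~\cite{P71}. Swanepoel settled the case $d=2$ and the case of the maximum norm, and proved the general bound $\min\{2^{kd},(k+1)^{(11^d-9^d)/2}\}$. The exponent in the second term was lowered to $5^{d+o(d)}$, see~\cite{S18}. Then A.~Polyanskii~\cite{P17}, improving an estimate of M.~Nasz\'odi, J.~Pach and K.~Swanepoel~\cite{NPS17} on arrangements of homothets, obtained the bound $k^{O(3^dd)}$. See also \cite{NS17} for a short proof of his estimate. In these polynomial bounds the exponent is exponential in $d$, whereas the conjectured exponent is $d$. Our first result closes this gap up to a polylogarithmic factor.

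\begin{theo}\label{thm:main}
There is an absolute constant $C$ such that, for $k\geq2$ and $d\geq3$, every locally $k$-distance set in a $d$-dimensional Minkowski space has at most
\[
k^{d(\log d)^C}
\]
points.
\end{theo}

For larger $k$ we get the conjectured exponent asymptotically.

\begin{theo}\label{thm:sharp}
For every $\varepsilon>0$ there is $d_0$ such that, for $d\geq d_0$ and $k\geq1$, every locally $k$-distance set in a $d$-dimensional Minkowski space has at most
\[
(k+1)^{(1+\varepsilon)d}\exp(d^{1+\varepsilon})
\]
points.
\end{theo}

Thus, if $d\to\infty$ and $k\geq\exp(d^c)$ for a fixed $c>0$, the largest size of a $k$-distance set over all $d$-dimensional norms is $k^{(1+o(1))d}$. We do not prove the exact bound $(k+1)^d$, and for $k$ below a power of $\log d$ the bound $2^{kd}$ is still better than ours. Both theorems are special cases of the following one.

\begin{theo}\label{thm:basic}
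There is an absolute constant $C$ such that the following holds for all sufficiently large $d$. Let $J$ be an integer and $\lambda$ a real number with $1\leq J\leq L$, $\lambda\geq1+1/L$ and $\lambda^{J+1}\leq L$. Then every locally $k$-distance set $X$ in a $d$-dimensional Minkowski space satisfies
\[
\log|X|\leq\Bigl(1+\frac1L\Bigr)\frac{\lambda}{\lambda-1}\,d\log(k+1)+d^{1+1/J}L^C.
\]
\end{theo}

As in~\cite{P17}, we repeatedly choose a point of $X$, called a \emph{pin}, and keep only the points on one sphere about it. Each pin costs a factor $k+1$, and \cite{P17} uses $O(3^dd)$ pins. To use fewer, we also pass to subsets on which a weighted sum of the normals of these spheres is nearly constant. By convexity, all chords are then nearly tangent to the spheres, so the next pin brings an independent normal. Fixing the sum in all $d$ coordinates after every pin would cost a factor exponential in $d^2$. The next lemma lets us work in subspaces of small dimension instead. One should think of $\ld(\Id+B)$ as the dimension of the range of $B$.

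\begin{lem}\label{lem:common}
Let $d$ be sufficiently large, let $Y$ be a non-empty finite set, and let $F:Y\times Y\to\R^d$ satisfy $F(y,x)=-F(x,y)$ and $|F(x,y)|\in\{0,1\}$. Suppose that $F$ is non-zero on at least $|Y|^2/(4L)$ pairs, and put
\[
F_x=\frac1{|Y|}\sum_{y\in Y}F(x,y)F(x,y)^{\top}.
\]
Then there are a number $\gamma\geq1/T$, a set $Y'\subset Y$ and positive semidefinite matrices $B$ and $P_x$, $x\in Y'$, such that
\[
|Y'|\geq e^{-T\gamma}|Y|,\qquad \ld(\Id+B)\leq T\gamma,
\]
and for every $x\in Y'$
\[
P_x\preceq B,\qquad P_x\preceq e^TF_x,\qquad \ld(\Id+P_x)\geq\gamma.
\]
\end{lem}

The proof of Lemma~\ref{lem:common} rests on an entropy inequality for mixtures of Gaussians (Lemma~\ref{lem:entropy}). We obtain it by testing a matrix field of known divergence against the Hessian of a Brenier potential. This idea is due to D.~Serre~\cite{Se18}; see also the work of M.~Fathi~\cite{F19} on Stein kernels and optimal transport. The inequality plays the role that ``planiness'' plays in the multilinear Kakeya theory~\cite{BCT06}.

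Section~\ref{sec:aux} contains the entropy inequality, the proof of Lemma~\ref{lem:common} and a lemma used to count pins. We prove Theorem~\ref{thm:basic} in Section~\ref{sec:basic} and deduce Theorems~\ref{thm:main} and~\ref{thm:sharp} in Section~\ref{sec:final}.

\section{Auxiliary Lemmas}\label{sec:aux}

From now on $d$ is sufficiently large. We write $h(\cdot)$ for differential entropy and $I(\cdot\,;\cdot)$ for mutual information, and use their standard properties~\cite{CT06}. We need three facts about matrices.
\begin{itemize}
\item[(M1)] If $0\prec M\preceq M'$ and $A\succeq0$, then $\ld(M'+A)-\ld M'\leq\ld(M+A)-\ld M$.
\item[(M2)] Adding $uu^\top$ to $M^{-1}$ divides $\det M$ by $1+|u|_M^2$.
\item[(M3)] A random matrix $A\succeq0$ satisfies $A\preceq s\,\E A$ with probability at least $1-d/s$.
\end{itemize}
For (M3), restrict to the range of $\E A$ and apply Markov's inequality to $\tr((\E A)^{-1}A)$.

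\subsection{An entropy inequality}

Let $h_0$ be the entropy of the standard Gaussian vector in $\R^d$.

\begin{lem}\label{lem:entropy}
Let $\Gamma\succeq0$ be a random matrix with finitely many values. Given $\Gamma$, let $g_1,\dots,g_r$ be independent centered Gaussian vectors with covariance $\Id+\Gamma$. Then
\[
\E\ld\bigl(\Id+\E[\Gamma\mid g_1,\dots,g_r]\bigr)\leq 2^{-r}\ld(\Id+\E\Gamma)+h(g_1,\dots,g_r)-rh_0 .
\]
\end{lem}

\begin{proof}
First let $r=1$ and $g=g_1$. Put $M_0=\Id+\E\Gamma$, which is the covariance of $g$, and $M_1=\Id+\E[\Gamma\mid g]$. Let $p$ be the density of $g$, and let $p_*$ be the centered Gaussian density with covariance $M_0^{-1}$. By Brenier's theorem~\cite{B91}, there is a convex function $\varphi$ on $\R^d$ such that $\nabla\varphi(g)$ has density $p_*$. By McCann's theorem~\cite{M97}, $p=(p_*\circ\nabla\varphi)\det\nabla^2\varphi$ almost everywhere, where $\nabla^2\varphi$ is the Hessian in the sense of Alexandrov. Taking logarithms and expectations, we get
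\begin{equation}\label{eq:MA}
\E\ld\nabla^2\varphi(g)=h_0-\tfrac12\ld M_0-h(g).
\end{equation}

The distributional Hessian of $\varphi$ is a positive semidefinite measure whose absolutely continuous part is $\nabla^2\varphi$. Condition on $\Gamma$ and integrate by parts against the Gaussian density; a cutoff justifies this because $\nabla\varphi(g)$ is square integrable. This gives
\[
\E\tr\bigl(M_1\nabla^2\varphi(g)\bigr)=\E\tr\bigl((\Id+\Gamma)\nabla^2\varphi(g)\bigr)\leq\E\langle\nabla\varphi(g),g\rangle\leq\bigl(\E|\nabla\varphi(g)|_{M_0}^2\,\E|g|_{M_0^{-1}}^2\bigr)^{1/2}=d.
\]
The matrix $M_1\nabla^2\varphi(g)$ has positive eigenvalues, so its log-determinant is at most its trace minus $d$. Together with \eqref{eq:MA}, this yields
\begin{equation}\label{eq:half}
\E\ld M_1\leq\tfrac12\ld M_0+h(g)-h_0 .
\end{equation}

For general $r$, put $D_s=\E\ld(\Id+\E[\Gamma\mid g_1,\dots,g_s])$ and $\eta_s=h(g_s\mid g_1,\dots,g_{s-1})-h_0\geq0$. Applying \eqref{eq:half} conditionally on $g_1,\dots,g_{s-1}$, we obtain $D_s\leq D_{s-1}/2+\eta_s$. Hence $D_r\leq2^{-r}D_0+\sum_s\eta_s$, as required.
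\end{proof}

\subsection{Proof of Lemma~\ref{lem:common}}

Put $r=\lceil3L\rceil$ and $\sigma_i=d^{-5i}$. Let $x,y_1,y_2,\dots$ be uniform in $Y$ and let $\xi_1,\xi_2,\dots$ be uniform in $\{0,1\}$, all independent. Put $G_l=\xi_lF(x,y_l)$. An \emph{observation of $G_1,\dots,G_q$ at scale $i$} is the $r$-tuple
\[
O=\Bigl(\sum_{l=1}^q t_{ls}G_l+\sigma_iz_s\Bigr)_{s=1}^r,
\]
where $t_{ls}\in\R$ and $z_s\in\R^d$ are fresh independent standard Gaussians. Its \emph{signal} is the same tuple without the terms $\sigma_iz_s$. Define
\[
a(q,i)=I(G_1,\dots,G_q;O\mid x).
\]
If $F(x,y_1)\neq0$, then an observation of $G_1$ carries at least a constant amount of information about $\xi_1$. Also, the Gaussian law maximizes entropy for a given covariance. Hence, for an absolute constant $c>0$,
\begin{equation}\label{eq:abounds}
a(1,i)\geq c/L,\qquad a(q,i)\leq rd\log(1+q\sigma_i^{-2}).
\end{equation}

\smallskip\noindent\emph{Choice of $q$ and $i$.} Choose integers $q,i\geq1$ maximizing $a(q,i)\,q^{-1+1/L}\,2^{-i/(2L)}$, and put $a=a(q,i)$. By \eqref{eq:abounds}, the maximum exists and is at least $c/(2L)$, which forces $q\leq d^2$ and $i\leq7L^2$. In particular $q^{1/L}\leq e^2$, so maximality gives
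\begin{equation}\label{eq:max}
a(2q,i+1)\leq2^{1-1/(2L)}a,\qquad c/L\leq a(1,i+2)\leq15a/q.
\end{equation}
Let $g$ be an observation of $G_1,\dots,G_{2q}$ at scale $i+1$, and let $U$ be its signal. Put
\[
\Gamma=\sigma_{i+1}^{-2}\sum_{l=1}^{2q}G_lG_l^\top,\qquad B=\E[\Gamma\mid g],\qquad P=d^{-10}\,\E[\Gamma\mid x,g].
\]

\smallskip\noindent\emph{The matrix $B$ is small.} Let $O_l$ be an observation of the single vector $G_l$ at scale $i+2$, with signal $U_l$, coupled so that $U=\sum_{l\leq 2q}U_l$. Since $2q\sigma_{i+2}^2\leq\sigma_{i+1}^2$, we can realize $g$ as $\sum_{l\leq 2q}O_l$ plus independent noise. The noises of the $O_l$ are independent, so
\[
I(U;g)\leq2q\,I(U_1;O_1)\leq2q\bigl(I(G_1;O_1)+r\log(1+\sigma_{i+2}^{-2})\bigr).
\]
Now we use the antisymmetry of $F$. As $x$ and $y_1$ are independent and play symmetric roles,
\[
I(x;O_1)\leq I(x;O_1\mid y_1)\leq I(G_1;O_1\mid y_1)=a(1,i+2).
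\]
Therefore $I(G_1;O_1)\leq I(x;O_1)+I(G_1;O_1\mid x)\leq2a(1,i+2)$. By \eqref{eq:max},
\begin{equation}\label{eq:info}
I(x;g)\leq I(U;g)\leq60a+O(qL^4)=O(L^5a).
\end{equation}
Given $\Gamma$, the components of $g/\sigma_{i+1}$ are independent Gaussians with covariance $\Id+\Gamma$, and $h(g/\sigma_{i+1})-rh_0=I(U;g)$. Also $2^{-r}\leq d^{-2}$ and $\ld(\Id+\E\Gamma)=O(dL^3)$. So Lemma~\ref{lem:entropy} gives
\begin{equation}\label{eq:Bsmall}
\E\ld(\Id+B)\leq I(U;g)+1.
\end{equation}

\smallskip\noindent\emph{The matrix $P$ is large.} Let $G'=(G_1,\dots,G_q)$. Given $x$, the two halves of $(G_1,\dots,G_{2q})$ are independent, and they enter $g$ symmetrically. Hence
\[
I(G';g\mid x)\leq\tfrac12a(2q,i+1)\leq2^{-1/(2L)}a.
\]
Let $O$ be a fresh observation of $G'$ at scale $i$. It is independent of $g$ given $x$ and $G'$, so
\[
I(G';O\mid x,g)=a-I(g;O\mid x)\geq a-I(G';g\mid x)\geq a/(4L).
\]
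On the other hand, given $x$ and $g$, each component of $O/\sigma_i$ has covariance at most $\Id+P$. Thus $I(G';O\mid x,g)\leq\frac r2\E\ld(\Id+P)$, and
\[
\E\ld(\Id+P)\geq a/(2rL).
\]

\smallskip\noindent\emph{Choice of $g$.} We have $\E[P\mid g]=d^{-10}B$ and $\E[P\mid x]=d^{-10}q\sigma_{i+1}^{-2}F_x$, and $q\sigma_{i+1}^{-2}\leq e^T$. By (M3), the event
\[
P\preceq B\quad\text{and}\quad P\preceq e^TF_x
\]
fails with probability at most $2d^{-9}$. Let $Z=\ld(\Id+P)$ on this event and $Z=0$ otherwise. Since $\ld(\Id+P)\leq d^2$ always and $a\geq c/(15L)$, we get $\E Z\geq a/L^3$.

Let $K(g)$ be the relative entropy of the law of $x$ given $g$ with respect to the uniform law, so that $\E K=I(x;g)$. Put $V=\ld(\Id+B)+K+1$. By \eqref{eq:info} and \eqref{eq:Bsmall}, $\E V\leq L^6a$. Hence we can fix a value of $g$ for which $\E[Z\mid g]\geq L^{-9}V$. Put
\[
\gamma=\tfrac12\E[Z\mid g],\qquad Y'=\{x\in Y:Z(x,g)\geq\gamma\},\qquad P_x=P(x,g).
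\]
Then $1\leq V\leq2L^9\gamma$, which gives $\gamma\geq1/T$ and $\ld(\Id+B)\leq T\gamma$. Since $Z\leq V$, the conditional probability $\pi$ of $Y'$ is at least $\gamma/V\geq1/(2L^9)$. By the data processing inequality, $K\geq\pi\log(|Y|/|Y'|)-\log2$. So
\[
\log(|Y|/|Y'|)\leq V/\pi\leq4L^{18}\gamma\leq T\gamma .
\]
The three conditions on $P_x$ follow from $Z(x,g)\geq\gamma$. \qed

\subsection{Weighted lists of vectors}\label{sec:lists}

Fix $0<\delta\leq e^{-T}$ and $\kappa\geq1/(L+1)$. Consider a list of vectors $f_1,\dots,f_m\in\R^d$ with $|f_l|\leq1$ and weights $1\geq\omega_1\geq\dots\geq\omega_m>\delta$. Put
\[
Q_n=\delta^2\Id+\sum_{l\leq n}\omega_l^2f_lf_l^\top .
\]
We call the list \emph{good} if every maximal block $n<l\leq n'$ of indices with a common weight $\omega$ satisfies
\[
\ld Q_{n'}-\ld Q_n\geq(n'-n)\bigl(\log2+2\kappa\log(\omega/\delta)\bigr).
\]

\begin{lem}\label{lem:lists}
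Suppose that the list is good, and let $\delta<W\leq1$.
\begin{itemize}
\item[(a)] The list stays good if all weights smaller than $W$ are raised to $W$.
\item[(b)] If all weights are at least $W$, $|f|\leq1$ and $W^2|f|_{Q_m^{-1}}^2\geq2(W/\delta)^{2\kappa}$, then the list stays good when $f$ is appended with weight $W$.
\item[(c)] $m\leq(1+1/L)\,d/\kappa$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Let $n<l\leq m$ be the last block, and put
\[
\psi(s)=\ld\Bigl(Q_n+\delta^2e^{2s}\sum_{l>n}f_lf_l^\top\Bigr)-\ld Q_n-(m-n)\log2 .
\]
Up to a constant, $\psi$ is a sum of functions $\log(1+\mu e^{2s})$ with $\mu\geq0$, so it is convex. Since $Q_n\succeq\delta^2\Id$, adding a term $\delta^2f_lf_l^\top$ at most doubles the determinant, so $\psi(0)\leq0$. Thus $\psi(s)/s$ is non-decreasing for $s>0$, and we may raise the weight of the last block. If it reaches the weight of the preceding block, the two blocks merge and their inequalities add up. We repeat this until the weight $W$ is reached.

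(b) Appending $f$ multiplies $\det Q_m$ by $1+W^2|f|^2_{Q_m^{-1}}$.

(c) Raise all weights to $1$. Then $2\kappa m\log(1/\delta)\leq d\log(1+m\delta^{-2})$, so
\[
\kappa m/d\leq1+\log(1+m)/(2T).
\]
This implies first that $m\leq d^2$, and then the claim.
\end{proof}

\section{Proofs of theorems}

\subsection{Proof of Theorem~\ref{thm:basic}}\label{sec:basic}

We may assume that $X$ is finite and non-empty. We write $A\lesssim A'$ if $A\leq L^{C}A'$ for an absolute constant $C$. By John's theorem we may assume that $\|v\|\leq|v|\leq\sqrt d\,\|v\|$ for all $v$. For distinct $x,y\in X$ choose $f_{xy}\in\R^d$ such that
\[
\langle f_{xy},v\rangle\leq\|v\|\ \text{ for all }v,\qquad\langle f_{xy},x-y\rangle=\|x-y\|,\qquad f_{yx}=-f_{xy},
\]
and put $f_{xx}=0$. Then $|f_{xy}|\leq1$, and
\begin{equation}\label{eq:outward}
\|x-y\|=\|x'-y\|\quad\text{implies}\quad\langle f_{xy},x-x'\rangle\geq0.
\end{equation}

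\smallskip\noindent\emph{Parameters.} Put $b=d^{1/J}\geq e$, $N=d^3$, $\tau=d^{-4}$ and $\kappa=1-1/\lambda$. Define $\beta_0=2T$ and $\beta_{j+1}=\lambda(\beta_j+1)+2T$ for $0\leq j\leq J$, and then
\[
\delta=e^{-\beta_{J+1}},\qquad w_j=\delta e^{\beta_j},\qquad\Lambda_j=e^T/w_j,\qquad W_j=e^{-2T}w_{j+1}.
\]
We have $w_j\leq1$, $\delta<W_0<\dots<W_J<1$ and $\log(1/\delta)\lesssim1$. Moreover,
\begin{equation}\label{eq:param}
\delta\Lambda_0=e^{-T},\qquad W_j\Lambda_{j+1}=e^{-T},\qquad (W_j/w_j)^2=e^2(W_j/\delta)^{2\kappa}.
\end{equation}
Good lists are understood with these $\delta$ and $\kappa$.

\smallskip\noindent\emph{The algorithm.} We shrink $X$ step by step, maintaining the following data:
\begin{itemize}
\item a non-empty set $Y\subset X$;
\item pins $y_1,\dots,y_m\in X$ with weights $\omega_1\geq\dots\geq\omega_m$ from $\{W_0,\dots,W_J\}$;
\item a matrix $M\succ0$;
\item for each \emph{level} $j\in\{0,\dots,J\}$, a \emph{load} $\ell_j\geq0$, a matrix $H_j\succeq0$, and matrices $P_{j,x}\succ0$ and $A_{j,x}\succeq0$ for $x\in Y$.
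\end{itemize}
At the start $Y=X$, there are no pins, $M=P_{j,x}=\delta^2\Id$, and $\ell_j$, $H_j$, $A_{j,x}$ are zero. We always write
\[
S(x)=\sum_l\omega_lf_{xy_l},\quad Q_x=\delta^2\Id+\sum_l\omega_l^2f_{xy_l}f_{xy_l}^\top,\quad E_j=M+H_j,\quad E_{J+1}=M+\Id .
\]
Informally, $S$ is known up to the directions in which $M$ is large. The matrix $H_j$ describes a common subspace of dimension about $b^j$. The normals found in it are stored in $A_{j,x}$, and move to $P_{j,x}$ once the corresponding pins have been placed.

After $t\leq N$ steps the following will hold for all $x,x'\in Y$ and all levels $j$.
\begin{itemize}
\item[(I1)] $\|x-y_l\|=\|x'-y_l\|$ for every $l$, and the list $(f_{xy_l})$ with weights $(\omega_l)$ is good.
\item[(I2)] $|S(x)-S(x')|_{M^{-1}}\leq t\tau/N$.
\item[(I3)] $P_{j,x}\preceq M$, $\ P_{j,x}\preceq3NQ_x$ and $A_{j,x}\preceq H_j$.
\item[(I4)] $\ld E_j-\ld M\leq\ell_j$.
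\end{itemize}
By (I1) and Lemma~\ref{lem:lists}(c), at all times
\begin{equation}\label{eq:pins}
m\leq(1+1/L)\,d/\kappa\lesssim d.
\end{equation}

Call a pair $(x,y)\in Y\times Y$ \emph{long} if $|x-y|_M>\|x-y\|/\Lambda_0$. A step begins with a \emph{contraction} if more than a quarter of the pairs are long, and with an \emph{extension} otherwise. If afterwards $\ell_j\geq b^j$ for some $j$, the step ends with a \emph{reset of level $j$}, for the largest such $j$. We stop when $|Y|<4$ or when $N$ steps have been made.

A reset of level $j$ sets $\ell_i$, $H_i$ and $A_{i,x}$ to zero for all $i\leq j$. So $\ell_j<b^j$ for all $j$ between steps. Every operation that adds to $H_0$ will add at least $1$ to $\ell_0$, so we also have $E_0=M$ between steps. The resets of levels at least $j$ cut the sequence of steps into \emph{$j$-epochs}.

We now describe the three operations. The \emph{cost} of an operation is the amount by which it decreases $\log|Y|$. Each operation will increase the maximum of the left side of (I2) by at most $\tau/(2N)$, which proves (I2).

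\smallskip\noindent\emph{Contraction.} For each $x\in Y$, there are fewer than $|Y|/4$ points $y\in Y$ for which the set
\[
Y_{xy}=\{z\in Y:|x-z|_M\leq|x-y|_M\}
\]
has fewer than $|Y|/4$ elements. So there is a long pair $(x,y)$ with $|Y_{xy}|\geq|Y|/4$. Put $u=(x-y)/|x-y|_M$, and note that $|u|\leq\sqrt d\,\Lambda_0$. By \eqref{eq:outward}, (I1) and (I2), any $z,z'\in Y$ satisfy
\[
\sum_l\omega_l|\langle f_{zy_l},z-z'\rangle|=\langle S(z),z-z'\rangle\leq\langle S(z)-S(z'),z-z'\rangle\leq\tau|z-z'|_M .
\]
For $z\in Y_{xy}$, apply this with $z'=x$ and with $z'=y$. As $|z-y|_M\leq2|x-y|_M$, we get $\sum_l\omega_l|\langle f_{zy_l},u\rangle|\leq3\tau$. By \eqref{eq:param}, $|u|_{Q_z}^2\leq de^{-2T}+9\tau^2\leq10\tau^2$. Hence (I3) gives
\begin{equation}\label{eq:tangent}
|u|_{P_{j,z}}^2\leq30N\tau^2\leq1/N\qquad(z\in Y_{xy},\ 0\leq j\leq J).
\end{equation}

By (I2), the numbers $\langle S(z),u\rangle$ lie in an interval of length $\tau$. Replace $Y$ by a subset of $Y_{xy}$, of size at least $|Y_{xy}|/(2N)$, on which they lie in an interval of length $\tau/(2N)$. Add $uu^\top$ to $M^{-1}$ and to every $P_{j,z}^{-1}$. Increase $H_0,\dots,H_J$ so that $E_0,\dots,E_J$ do not change, and add $1$ to every load.

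By (M2), $\ld M$ drops by $\log2$, and the invariants are preserved. By \eqref{eq:tangent}, (M2) and (M1), each of $\ld P_{j,z}$ and $\ld(P_{j,z}+A_{j,z})$ drops by at most $1/N$. The cost is at most $\log(8N)$.

\smallskip\noindent\emph{Extension.} Since $|Y|\geq4$, at least half of the pairs $(x,y)$ are not long and have $x\neq y$. For such a pair, $\|x-y\|\leq|f_{xy}|_{M^{-1}}|x-y|_M$ gives $|f_{xy}|_{E_0^{-1}}\geq\Lambda_0$. Define its \emph{level} to be the largest $j\leq J$ with $|f_{xy}|_{E_j^{-1}}\geq\Lambda_j$. The pairs $(x,y)$ and $(y,x)$ have the same level. Since $E_{J+1}\succeq\Id$, a pair of level $i$ satisfies
\begin{equation}\label{eq:inside}
|f_{xy}|_{E_{j+1}^{-1}}\leq\Lambda_{j+1}\qquad(i\leq j\leq J).
\end{equation}

Choose a level $j$ taken by at least $|Y|^2/(2J+2)\geq|Y|^2/(4L)$ pairs. Let $\tilde f_{xy}=f_{xy}$ for the pairs of level $j$, and $\tilde f_{xy}=0$ for all other pairs. Let $F(x,y)$ be the unit vector in the direction of $E_j^{-1/2}\tilde f_{xy}$, or zero if $\tilde f_{xy}=0$. Apply Lemma~\ref{lem:common} to $F$, and put $\tilde P_x=E_j^{1/2}P_xE_j^{1/2}$. Since $e^T\Lambda_j^{-2}\leq w_j^2$,
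\begin{equation}\label{eq:stored}
\tilde P_x\preceq\frac{w_j^2}{|Y|}\sum_{y\in Y}\tilde f_{xy}\tilde f_{xy}^\top\qquad(x\in Y').
\end{equation}
Replace $Y$ by $Y'$. Add $E_j^{1/2}BE_j^{1/2}$ to $H_j$, add $\tilde P_x$ to $A_{j,x}$, and add $T\gamma$ to $\ell_j$. We call this an extension \emph{of level $j$} with \emph{gain} $\gamma$.

The invariants are preserved, and the cost is at most $T\gamma$. Before the operation we had $P_{j,x}+A_{j,x}\preceq E_j$. So by (M1), $\ld(P_{j,x}+A_{j,x})$ grows by at least $\ld(\Id+P_x)\geq\gamma$.

\smallskip\noindent\emph{Reset of level $j$.} Let $\mathcal T$ be the set of extensions of level $j$ in the current $j$-epoch. We call the reset \emph{productive} if they account for at least half of $\ell_j$. The reset has four parts.

(1) Raise all weights smaller than $W_j$ to $W_j$. By Lemma~\ref{lem:lists}(a), the lists stay good.

(2) If the reset is productive, we place new pins. For $t\in\mathcal T$, let $Y_t$ be the set $Y$ just before the extension $t$, and let $\tilde f^{\,t}_{xy}$ be the vectors used in it. Sample $N_0=\lceil2N\delta^{-4}\rceil$ independent uniform points $y_{ts}$ from each $Y_t$, and write $f_{ts}(x)=\tilde f^{\,t}_{xy_{ts}}$. For fixed $x\in Y$, the matrix $N_0^{-1}\sum_{t,s}f_{ts}(x)f_{ts}(x)^\top$ differs from its mean by at most $\delta^2$ in the Frobenius norm with probability at least $1/2$, by Chebyshev's inequality. So by \eqref{eq:stored} we can fix a sample such that at least half of the points $x\in Y$ satisfy
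\begin{equation}\label{eq:sample}
A_{j,x}\preceq\delta^2\Id+\frac{w_j^2}{N_0}\sum_{t,s}f_{ts}(x)f_{ts}(x)^\top .
\end{equation}
Discard the other points.

Each remaining $x$ now extends its own list greedily. As long as there is an index $(t,s)$ with $w_j|f_{ts}(x)|_{Q_x^{-1}}>1$, it appends $y_{ts}$ with weight $W_j$ and updates $Q_x$. For such an index the pair $(x,y_{ts})$ had level $j$ in the extension $t$, so $f_{ts}(x)=f_{xy_{ts}}$. By \eqref{eq:param} and Lemma~\ref{lem:lists}(b), the list stays good, and so the process ends by Lemma~\ref{lem:lists}(c).

There are at most $(NN_0)^\mu$ sequences of $\mu$ indices. Hence, for some $\mu\geq0$, one sequence of length $\mu$ is chosen by a fraction at least $\frac12(2NN_0)^{-\mu}$ of the points. Keep these points and make the sequence the new pins. Then keep a fraction at least $(k+1)^{-\mu}$ of the points so that each new pin is equidistant from all of them. This is the only place where the assumption on $X$ is used. Part (2) costs at most
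\begin{equation}\label{eq:cost2}
\log4+\mu\log(2NN_0)+\mu\log(k+1).
\end{equation}
Now $w_j^2f_{ts}(x)f_{ts}(x)^\top\preceq Q_x$ for all $x\in Y$ and all $(t,s)$, so \eqref{eq:sample} gives
\begin{equation}\label{eq:AQ}
A_{j,x}\preceq2|\mathcal T|\,Q_x .
\end{equation}

(3) Let $\Delta(x)$ be the change of $S(x)$ caused by (1) and (2). Every earlier reset of level at least $j$ left all weights at least $W_j$. So each pin $y$ contributing to $\Delta$ comes from an extension of some level $i\leq j$ in the current $j$-epoch, and in that extension $(x,y)$ had level $i$ for every $x$ now in $Y$. If $j<J$, the matrix $E_{j+1}$ has not decreased since then, because no reset of level greater than $j$ has occurred. Thus \eqref{eq:inside} still holds for these pairs; for $j=J$ it always holds. By \eqref{eq:param},
\[
|\Delta(x)|_{E_{j+1}^{-1}}\leq mW_j\Lambda_{j+1}=me^{-T}.
\]
Take linear coordinates in which $M$ is the identity and $E_{j+1}$ is diagonal, with entries $\nu_1,\dots,\nu_d\geq1$. The $n$-th coordinate of $\Delta(x)$ has absolute value at most $me^{-T}\sqrt{\nu_n}$. Cut its range into $\lfloor\nu_n\rfloor$ equal intervals, each of length at most $4me^{-T}$. The resulting boxes have diameter at most $4\sqrt d\,me^{-T}\leq\tau/(2N)$ in the norm $|\cdot|_{M^{-1}}$. Keep the points $x$ for which $\Delta(x)$ lies in the most popular box.

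The cost is at most $\sum_n\log\nu_n=\ld E_{j+1}-\ld M$. For $j<J$ this is at most $\ell_{j+1}<b^{j+1}$, by (I4) and the choice of $j$. For $j=J$, note that $M^{-1}$ increases only in contractions, so $M^{-1}\preceq(\delta^{-2}+Nd\Lambda_0^2)\Id\preceq2\delta^{-2}\Id$. Then the cost is $\ld(\Id+M^{-1})\lesssim d=b^J$. In both cases part (3) costs $\lesssim b^{j+1}$.

(4) If the reset is productive, replace $M$ by $M+H_j$ and $P_{j,x}$ by $P_{j,x}+A_{j,x}$. In either case, set $\ell_i$, $H_i$ and $A_{i,x}$ to zero for all $i\leq j$.

Increasing $M$ preserves (I2), and it preserves (I4) by (M1). The relation $P_{j,x}\preceq M$ persists because $A_{j,x}\preceq H_j$. The matrix $Q_x$ never decreases, and the sets $\mathcal T$ of different resets are disjoint. So \eqref{eq:AQ} gives $P_{j,x}\preceq(1+2N)Q_x$. Thus all invariants hold after the reset.

\smallskip\noindent\emph{The total cost.} Fix a point $x$ of the final set $Y$. Let $n_c\leq N$ be the number of contractions. Let $\mathcal G_j$ be the total gain of the extensions of level $j$ in those $j$-epochs that end with a productive reset of level $j$. In such an epoch we follow $\ld(P_{j,x}+A_{j,x})$, and in every other $j$-epoch we follow $\ld P_{j,x}$. Together with (I3), this shows that at the end
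\begin{equation}\label{eq:potential}
2d\log\delta+\mathcal G_j-1\leq\ld P_{j,x}\leq\ld(3NQ_x)\leq d\log\bigl(3N(m+1)\bigr).
\end{equation}
Hence $\mathcal G_j\lesssim d$ for every $j$.

Each contraction lowers $\ld M$ by $\log2$. By (I4), a productive reset of level $j$ raises it by at most $\ell_j$, and these loads sum to at most $2T\mathcal G_j$. Nothing else changes $M$. At the start $\ld M=2d\log\delta$, and at the end $\ld M\geq\ld P_{0,x}\geq2d\log\delta-1$. Therefore
\[
n_c\log2\leq1+2T\sum_j\mathcal G_j\lesssim d.
\]

At a non-productive reset, contractions account for more than half of the load. So the values of $\ell_j$ at all resets of level $j$ sum to at most $2T\mathcal G_j+2n_c\lesssim d$. Each of them is at least $b^j$, so there are $\lesssim d/b^j$ resets of level $j$.

The remaining $j$-epochs end with a reset of a higher level or with the end of the algorithm. Their number is $\lesssim1+\sum_{i>j}d/b^i\lesssim d/b^j$. In each of them the extensions of level $j$ add less than $b^j$ to the load, since otherwise the last of these extensions would be followed by a reset of level $j$. It follows that the sum of $T\gamma$ over all extensions is $\lesssim d$. As $T\gamma\geq1$, there are $\lesssim d$ extensions.

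So the algorithm makes fewer than $N$ steps, and it stops with $|Y|<4$. The contractions and extensions cost $\lesssim d$ in total. Parts (3) of the resets cost $\lesssim\sum_j(d/b^j)\,b^{j+1}\lesssim bd$. By \eqref{eq:cost2} and \eqref{eq:pins}, parts (2) cost $m\log(k+1)$ plus an amount $\lesssim d$. Therefore
\[
\log|X|\leq m\log(k+1)+bd\,L^C
\]
for an absolute constant $C$. It remains to substitute $b=d^{1/J}$ and \eqref{eq:pins}. \qed

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:sharp}}\label{sec:final}

For Theorem~\ref{thm:main}, first let $d$ be large. Apply Theorem~\ref{thm:basic} with $J=\lfloor L\rfloor$ and $\lambda=1+1/J$. Then $\lambda^{J+1}\leq4$, $\lambda/(\lambda-1)=J+1$ and $d^{1/J}\leq e^2$. Hence
\[
\log|X|\leq2(L+1)\,d\log(k+1)+e^2dL^C,
\]
which is at most $dL^{C+1}\log k$ for $k\geq2$, as we may assume $C\geq2$. A space of smaller dimension $d\geq3$ embeds isometrically in a space of a fixed large dimension. Since $\log d>1$, these finitely many dimensions are covered by increasing the constant.

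For Theorem~\ref{thm:sharp}, take $J=\lceil2/\varepsilon\rceil$ and $\lambda=1+2/\varepsilon$, so that $\lambda/(\lambda-1)=1+\varepsilon/2$. If $d$ is large in terms of $\varepsilon$, then Theorem~\ref{thm:basic} applies, $(1+1/L)(1+\varepsilon/2)\leq1+\varepsilon$, and $d^{1+1/J}L^C\leq d^{1+\varepsilon}$. \qed

\begin{thebibliography}{99}

\bibitem{BCT06} J.~Bennett, A.~Carbery, T.~Tao, \emph{On the multilinear restriction and Kakeya conjectures}, Acta Math. {\bf196} (2006), 261--302.

\bibitem{B91} Y.~Brenier, \emph{Polar factorization and monotone rearrangement of vector-valued functions}, Comm. Pure Appl. Math. {\bf44} (1991), 375--417.

\bibitem{CT06} T.\,M.~Cover, J.\,A.~Thomas, \emph{Elements of Information Theory}, 2nd ed., Wiley, 2006.

\bibitem{F19} M.~Fathi, \emph{Stein kernels and moment maps}, Ann. Probab. {\bf47} (2019), 2172--2185.

\bibitem{M97} R.\,J.~McCann, \emph{A convexity principle for interacting gases}, Adv. Math. {\bf128} (1997), 153--179.

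\bibitem{NPS17} M.~Nasz\'odi, J.~Pach, K.~Swanepoel, \emph{Arrangements of homothets of a convex body}, arXiv:1608.04639.

\bibitem{NS17} M.~Nasz\'odi, K.~Swanepoel, \emph{Arrangements of homothets of a convex body II}, arXiv:1705.09253.

\bibitem{P71} C.\,M.~Petty, \emph{Equilateral sets in Minkowski spaces}, Proc. Amer. Math. Soc. {\bf29} (1971), 369--374.

\bibitem{P17} A.~Polyanskii, \emph{Pairwise intersecting homothets of a convex body}, Discrete Math. {\bf340} (2017), 1950--1956.

\bibitem{Se18} D.~Serre, \emph{Divergence-free positive symmetric tensors and fluid dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire {\bf35} (2018), 1209--1234.

\bibitem{S99} K.~Swanepoel, \emph{Cardinalities of $k$-distance sets in Minkowski spaces}, Discrete Math. {\bf197/198} (1999), 759--767.

\bibitem{S18} K.~Swanepoel, \emph{Combinatorial distance geometry in normed spaces}, arXiv:1702.00066.

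\end{thebibliography}

\end{document}
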